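\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsthm,amsmath,amssymb,enumerate,cite}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mmse}{\mathrm{mmse}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\ii}{\mathrm{i}}
\allowdisplaybreaks

\begin{document}

\title{Computational Limits of Sparse Recovery at Linear Sparsity: A Low-Degree Converse for General Observation Channels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study sparse recovery from linear or nonlinear observations when the number of samples and the number of salient variables are proportional to the dimension $N$. In this regime approximate message passing (AMP) often needs more samples than information theory requires, and efficient estimators are conjectured to do no better. We prove the conjecture for low-degree estimators. The variables are Gaussian, the coefficients are IID with finite moments, and the observation channel is arbitrary and may be noiseless. We show that no polynomial of degree at most $N^{1/20}$ in the variables, with arbitrary dependence on the outcomes, improves on the mean-square error at the first stable fixed point of the AMP state evolution. This holds for estimating the coefficients and for estimating the support. It yields a sharp sampling threshold for noiseless compressive sensing, a gap to the information-theoretic limit for Bernoulli--Gaussian signals at every sparsity level, and corresponding bounds for binary regression and phase retrieval. The proof is an induction on the degree that removes one row or one small group of columns at a time.
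\end{abstract}

\section{Introduction}

We consider $N$ variables, of which only those in an unknown set $S$ affect an outcome. The effect passes through a coefficient vector $\beta$ with support $S$ and an observation channel:
\begin{equation}\label{eq:model}
Z=X\beta/\sqrt N,\qquad Y_t\sim P_{Y|Z}(\,\cdot\mid Z_t),\quad t=1,\dots,T .
\end{equation}
The matrix $X$ is $T\times N$ and Gaussian. The task is to estimate $S$ or $\beta$ from $(X,Y)$.

Aksoylar, Atia and Saligrama \cite{AAS} treated such problems as channel coding problems. With $K=|S|$, their conditions on the number of samples have the form
\begin{equation}\label{eq:aas}
T>\max_{\tilde S\subset S}\ \frac{\log\binom{N-|\tilde S|}{K-|\tilde S|}}{I_{\tilde S}},
\end{equation}
where $I_{\tilde S}$ is the information that one outcome carries about the rest of the salient variables once $\tilde S$ is known. Their decoder searches over all supports. One stated purpose of their bounds is to locate gaps between tractable algorithms and the information limit. A bound like \eqref{eq:aas} cannot tell whether such a gap can be closed. That takes a converse for estimators of limited complexity.

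We prove such a converse when $T/N\to\alpha$ and $K$ is proportional to $N$. Let $\rho=\E\beta_1^2$. Two scalar functions enter.
\begin{itemize}
\item $q(s)$ is the energy of the best estimate of one coefficient from a Gaussian observation at signal-to-noise ratio $s$.
\item $J(x)$ is the Fisher information in one outcome when a part of $Z_t$ with variance $x$ is known.
\end{itemize}
Our result says that if
\begin{equation}\label{eq:barrier}
q\big(\alpha J(x)\big)<x\qquad\text{for some }x\in(0,\rho),
\end{equation}
then a low-degree estimator does no better than one that sees each coefficient through a Gaussian channel at signal-to-noise ratio $\alpha J(x)$.

The map $x\mapsto q(\alpha J(x))$ is the state evolution of Bayes AMP. So the obstacle that stops AMP stops every low-degree estimator. The condition is also related to \eqref{eq:aas}. If $\tilde S$ carries energy $x$, the conditional mutual information given $\beta$ is a function $I(x)$, and under mild regularity $J=-2I'$. The information bound involves this function, and the computational bound involves its derivative.

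\noindent\textbf{Linear channels:}
For $Y=Z$ plus Gaussian noise, \eqref{eq:barrier} is a condition on the scalar minimum mean-square error. Without noise, low-degree estimators fail when $\alpha<\sup_s s\,\mmse(s)$, and the error of AMP tends to zero above this value.

\noindent\textbf{Nonlinear channels:}
The converse makes no assumption on $P_{Y|Z}$. It covers quantized, logistic and phaseless observations, with or without noise.

\noindent\textbf{Support recovery:}
The target may be a function $\psi(\beta_j)$ of each coefficient. The choice $\psi(b)=1\{b\neq0\}$ gives the membership of $j$ in $S$.

\section{Related Work and Summary of Contributions}

\subsection{Linear Model}

The information limits of the linear model in this regime are known \cite{WV,RP}, and support recovery was studied in \cite{RG}. AMP was introduced in \cite{DMM} and analyzed in \cite{BM}. Krzakala et al.\ \cite{KMSSZ} identified a range of sampling rates in which recovery is possible but Bayes AMP fails. Spatially coupled matrices remove this range \cite{KMSSZ,DJM}. For IID matrices it is believed to be computationally hard. Convex penalties do not overcome it \cite{CM}.

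\subsection{Nonlinear Models and Restricted Estimators}

Scarlett and Cevher \cite{SC} sharpened the framework of \cite{AAS}. Barbier et al.\ \cite{BKMMZ} found the optimal error for generalized linear models and compared it with that of generalized AMP \cite{Rangan,JM}. Celentano, Montanari and Wu \cite{CMW} proved that AMP is optimal among first-order methods with a fixed number of iterations.

Low-degree polynomials are a standard model of efficient estimation \cite{SW,Wein}. Degree $O(\log N)$ already allows spectral methods, so a converse should reach well beyond logarithmic degree. The closest results concern a low-rank signal in additive Gaussian noise.
\begin{itemize}
\item Montanari and Wein \cite{MW} showed that polynomials of constant degree do not beat AMP in rank-one matrix estimation.
\item Sohn and Wein \cite{SoW} located sharp thresholds for nontrivial estimation at polynomial degree, in this and related models.
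\item Li \cite{Li} obtained a bound at the AMP error level for growing degree, using cumulants conditioned on an auxiliary scalar Gaussian channel.
\item Tsirkas, Wang and Zadik \cite{TWZ} related low-degree bounds to the Franz--Parisi potential.
\end{itemize}
For regression, Bandeira et al.\ \cite{BEHSWZ} proved low-degree bounds for detection at sublinear sparsity. We know of no earlier low-degree bound that matches the AMP error in model \eqref{eq:model}, even for the linear channel at constant degree.

\subsection{Key Ideas and New Bounds}

\noindent\textbf{Missing noise:}
Cumulant arguments use Gaussian noise that is independent of the signal. In \eqref{eq:model}, conditionally on $(\beta,Z)$, the matrix $X$ has no noise in the direction of $\beta$. We do not expand in cumulants.

\noindent\textbf{An inequality that reproduces itself:}
We bound the ratio $\E\ip{f}{\beta}^2/(N\,\E|f|^2)$ over all $f$ of a given degree, together with an analogous ratio for the rows. The row bound at degree $n-1$ gives the column bound at degree $n$, and vice versa. These two steps are the two halves of state evolution. The strict inequality in \eqref{eq:barrier} absorbs the error of each step, so errors do not accumulate.

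\noindent\textbf{Borrowed tools:}
Removing one row or column is the cavity method \cite{MPV}. The calculus of Wick polynomials is classical \cite{Janson}. An auxiliary scalar channel tuned to the AMP fixed point also appears in \cite{Li}.

Table~\ref{tab} lists some consequences. Section~\ref{sec:setup} fixes the model. Section~\ref{sec:nec} states and proves the converse, and Section~\ref{sec:suf} compares it with AMP. Sections~\ref{sec:lin} and~\ref{sec:non} contain applications. Two scalar lemmas are proved in the appendix.

\begin{table}[h]
\renewcommand{\arraystretch}{1.3}
\caption{Sampling rates $\alpha$ for recovery with vanishing error (up to sign in the last row). Decimal entries are numerical evaluations reported in \cite{KMSSZ,BKMMZ}. Theorem~\ref{thm:main} shows that the last column limits all estimators of degree at most $N^{1/20}$.}
\label{tab}
\centering
\begin{tabular}{|l|l|c|c|}
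\hline
\textbf{Channel}&\textbf{Coefficients}&\textbf{Unrestricted decoder}&\textbf{Threshold from \eqref{eq:barrier}}\\\hline
$Y=Z$&Bernoulli--Gaussian, $K/N\to\kappa$&$\kappa$&$\sup_s s\,\mmse(s)>\kappa$\\
$Y=Z$&the same, $\kappa=0.4$&$0.4$&$0.59$\\
$Y=\mathrm{sign}(Z)$&$\pm1$&$1.249$&$1.493$\\
$Y=|Z|$&Gaussian&$1$&$1.13$\\\hline
\end{tabular}
\end{table}

\section{Problem Setup}\label{sec:setup}

\textbf{Notation.}
We write $|\cdot|$ for the Euclidean norm of an array and $\ip{\cdot}{\cdot}$ for contraction over matching indices. The symbols $\xi$ and $G$, with or without indices, denote independent standard Gaussian variables or arrays.

\textbf{Assumptions.}
\begin{enumerate}[({A}1)]
\item The entries of $X$ are IID standard Gaussian, and $T/N\to\alpha\in(0,\infty)$.
\item The coefficients $\beta_j$ are IID and independent of $X$. Their distribution is fixed and has finite moments of all orders, and $\rho=\E\beta_1^2>0$.
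\item The outcomes are conditionally independent and follow \eqref{eq:model}. Here $P_{Y|Z}$ is a fixed Markov kernel into a standard Borel space.
\end{enumerate}

\textbf{Estimators.}
An estimator $f(X,Y)\in\R^N$ has \emph{degree at most $D$} if, for each value of $Y$, its entries are polynomials of total degree at most $D$ in the entries of $X$. The coefficients may be arbitrary measurable functions of $Y$ and may depend on the model. The target is $\psi(\beta)=(\psi(\beta_j))_j$, where $\psi$ is a fixed measurable function with $|\psi(b)|\le C(1+|b|)$.

\textbf{Scalar channels.}
For $s\ge0$ let
\[
q_\psi(s)=\E\Big[\E\big[\psi(\beta_1)\mid \sqrt s\,\beta_1+\xi\big]^2\Big],\qquad \mmse_\psi(s)=\E\psi(\beta_1)^2-q_\psi(s).
\]
We omit $\psi$ when it is the identity. For $0\le x<\rho$ let $\Omega=\sqrt x\,\xi_1$, $Z=\Omega+\sqrt{\rho-x}\,\xi_2$ and $Y\sim P_{Y|Z}(\cdot\mid Z)$, and set
\[
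J(x)=\frac{\E\big[\E[Z-\Omega\mid\xi_1,Y]^2\big]}{(\rho-x)^2}.
\]

Finally, let $\mathcal M$ be the unordered multiset $\{\beta_1,\dots,\beta_L\}$, let $R_i=\sqrt s\,\beta_i+\xi_i$, and put
\[
q^L_\psi(s)=\E\Big[\E[\psi(\beta_1)\mid R_1,\dots,R_L,\mathcal M]^2\Big].
\]

\begin{lemma}\label{lem:scalar}
\begin{enumerate}[(a)]
\item If $(V_n,O_n)\to(V,O)$ in total variation and the $V_n^2$ are uniformly integrable, then $\E[\E[V_n|O_n]^2]\to\E[\E[V|O]^2]$.
\item The functions $q_\psi$ and $J$ are continuous and nondecreasing.
\item For each $s$, $q_\psi^L(s)\to q_\psi(s)$ as $L\to\infty$.
\end{enumerate}
\end{lemma}

The proof is in the appendix. Part (c) is a version of a known fact in compound estimation; see \cite{GR}.

\section{Necessary Conditions for Recovery}\label{sec:nec}

\begin{theorem}\label{thm:main}
Assume (A1)--(A3), and let $x\in(0,\rho)$ satisfy $q(\alpha J(x))<x$. Every sequence of estimators $f$ of degree at most $N^{1/20}$ satisfies
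\begin{equation}\label{eq:mse}
\liminf_{N\to\infty}\ \frac1N\,\E|f-\psi(\beta)|^2\ \ge\ \mmse_\psi\big(\alpha J(x)\big).
\end{equation}
Moreover, there are events $\mathcal E_N$, not depending on $f$, such that $\Pr[\mathcal E_N]\to1$ and
\begin{equation}\label{eq:overlap}
\E\big[\ip f\beta^2\,1_{\mathcal E_N}\big]\le (x+o(1))\,N\,\E|f|^2 .
\end{equation}
\end{theorem}

\begin{remark}
The second statement is the relevant one when the model is invariant under $\beta\mapsto-\beta$. In that case the mean-square error for $\beta$ is trivially $\rho$.
\end{remark}

We deduce the theorem from a statement about the model obtained by conditioning on $Y$ and on some side information. Fix constants $L,x,s,\delta>0$, and put $d=\lfloor N^{1/20}\rfloor$. Let $T\le N/\delta$ and $x+\delta\le\varrho\le1/\delta$. Consider the following model.
\begin{enumerate}[({B}1)]
\item The indices $1,\dots,N$ are partitioned into blocks of size at most $L$, and the subvectors $\beta_B$ are independent. Almost surely $|\beta_j|\le d$ for all $j$, and $|\beta|^2=\varrho N$.
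\item The variables $Z_1,\dots,Z_T$ are independent of each other and of $\beta$, and $|Z_t|\le d$.
\item With $p=\beta/\sqrt N$ and $\Pi=I-pp^\top/\varrho$, we have $X=W\Pi+Zp^\top/\varrho$, where $W$ is an independent standard Gaussian matrix.
\end{enumerate}
For $j$ in block $B$, and with $\Omega_t=(x/\varrho)Z_t+\sqrt{x-x^2/\varrho}\;\xi$, define
\[
q_j^\psi=\E\Big[\E\big[\psi(\beta_j)\mid\sqrt s\,\beta_B+\xi\big]^2\Big],\qquad
\gamma_t^2=\frac{\E\big[\E[Z_t-\Omega_t\mid\Omega_t]^2\big]}{(\varrho-x)^2}.
\]
We write $q_j$ when $\psi$ is the identity.

\begin{proposition}\label{prop:main}
Suppose that
\begin{equation}\label{eq:slack}
\sum_j q_j\le(x-\delta)N,\qquad \sum_t\gamma_t^2\le(s-\delta)N .
\end{equation}
Then every polynomial map $f:\R^{T\times N}\to\R^N$ of degree at most $d$ satisfies
\[
\E\ip{f(X)}{\psi(\beta)}\le\Big(\big(\textstyle\sum_jq_j^\psi\big)^{1/2}+o(\sqrt N)\Big)\big(\E|f|^2\big)^{1/2},\qquad
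\E\ip{f(X)}\beta^2\le(x+o(1))N\,\E|f|^2 .
\]
The error terms depend only on $N,L,x,s,\delta$ and $\psi$.
\end{proposition}

\subsubsection*{Proof of Theorem \ref{thm:main}}
By continuity there is $s>\alpha J(x)$ with $q(s)<x$. Take $\delta>0$ so small that
\[
\alpha J(x)<s-2\delta,\quad q(s)<x-3\delta,\quad x+2\delta<\rho,\quad \max(\rho,\alpha)<1/(2\delta).
\]
By Lemma~\ref{lem:scalar}(c), choose $L$ with $q^L(s)\le q(s)+\delta$ and $q^L_\psi(s)\le q_\psi(s)+\delta$. Split the indices into consecutive blocks of size $L$, the last one possibly shorter.

Let $\mathcal G$ consist of the multiset of coefficients in each block, the outcomes $Y$, and the indicators $1\{|Z_t|>d\}$. The multisets determine $\varrho=|\beta|^2/N$. Given the multisets:
\begin{itemize}
\item the blocks are independent uniform arrangements of their entries;
\item the $Z_t$ are IID $\mathcal N(0,\varrho)$ and independent of $\beta$;
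\item $X$ has the representation (B3).
\end{itemize}
Conditioning further on the rest of $\mathcal G$ changes only the individual laws of the $Z_t$. So (B1)--(B3) hold conditionally on $\mathcal G$ whenever all $|\beta_j|$ and $|Z_t|$ are at most $d$. This event is $\mathcal G$-measurable, and its probability tends to one by (A2).

The law of large numbers over blocks gives, in probability,
\[
\varrho\to\rho,\quad \tfrac1N\textstyle\sum_jq_j\to q^L(s),\quad \tfrac1N\sum_jq^\psi_j\to q^L_\psi(s),\quad \tfrac1N|\psi(\beta)|^2\to\E\psi(\beta_1)^2 .
\]
Given the multisets, with $\varrho\ge x+\delta$, the $\gamma_t^2$ are IID. Their second moment is at most $3/(\varrho-x)^2$ by Jensen's inequality. Their mean is $J(x)$ computed with variance $\varrho$ and with output $(Y_t,1\{|Z_t|>d\})$. By Lemma~\ref{lem:scalar}(a), this mean tends to $J(x)$ as $\varrho\to\rho$ and $d\to\infty$. Hence $\frac1N\sum_t\gamma_t^2\to\alpha J(x)$ in probability.

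It follows that there is a $\mathcal G$-measurable event $\mathcal E_N$, of probability tending to one, on which the hypotheses of Proposition~\ref{prop:main} hold and
\[
\textstyle\sum_jq_j^\psi\le N(q_\psi(s)+2\delta),\qquad |\psi(\beta)|^2\ge N(\E\psi(\beta_1)^2-\delta).
\]
Given $\mathcal G$, the estimator is a fixed polynomial in $X$. The second bound of the proposition gives \eqref{eq:overlap}. The first bound, with $a^2-2ac\ge-c^2$, gives on $\mathcal E_N$
\[
\E\big[|f-\psi(\beta)|^2\mid\mathcal G\big]\ge N\big(\mmse_\psi(s)-3\delta-o(1)\big).
\]
Take expectations and let $N\to\infty$. Then let $\delta\downarrow0$ and $s\downarrow\alpha J(x)$. \hfill\qed

The rest of this section proves Proposition~\ref{prop:main}. Constants $C$ and the $O(\cdot)$ notation depend only on $L,x,s,\delta,\psi$. We set
\[
\tau=d^{-1},\qquad\sigma=d^{-6},\qquad\lambda=\frac{x\varrho}{\varrho-x},\qquad M=I-(1-\tau)\frac{pp^\top}{\varrho}.
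\]
Note that $\sqrt N\ge d^{10}$. The matrix $M$ has eigenvalue $\tau$ on $p$ and eigenvalue $1$ on $p^\perp$.

\subsection{Polynomials in Wick Variables}

A \emph{Wick variable} is $\omega=W+\ii G$, where $W$ and $G$ are independent standard Gaussians. For a polynomial $\Phi$ in independent Wick variables, let $[\Phi]$ denote its average over all the $G$'s. Then $[\omega^k]$ is the Hermite polynomial $\mathrm{He}_k(W)$. Hence, for any subfamily $\omega$ with real parts $W$,
\begin{equation}\label{eq:fock}
\E_W[\Phi]=\big[\Phi|_{\omega=0}\big],\qquad
\E_W\big|[\Phi]\big|^2=\sum_{l\ge0}\frac1{l!}\Big|\big[\nabla_\omega^l\Phi|_{\omega=0}\big]\Big|^2 .
\end{equation}
In particular, setting some Wick variables to zero does not increase the second moment.

We use independent Wick variables $\omega_{tj}$ for $t\ge1$ and $j\le N$, $\omega'_j$ for $j\le N$, and $\omega''_t,\omega^\circ_t$ for $t\le T$. The real part of $(\omega_{tj})_{t\le T}$ is the matrix $W$ of (B3). With further Gaussians $G_t$, which the bracket also averages, put
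\[
\eta_t=\frac{Z_t+\ii\sqrt\varrho\,G_t}{\varrho},\qquad \zeta_t=\eta_t+\tau\omega_t^\circ\qquad(t\le T),
\]
and put $\zeta_t=0$ for $t>T$.

An \emph{expression} is a polynomial in $\omega,\omega',\omega'',\zeta$ whose coefficients are bounded real functions of $\beta$. For an array $\Phi$ of expressions, $[\Phi]$ is real, and we write $\|\Phi\|^2=\E|[\Phi]|^2$. For ordinary random variables, $\|\cdot\|$ is the $L^2$ norm. Each inequality below extends to arrays with additional, uncontracted indices by summing squares.

\begin{lemma}\label{lem:basic}
Let $\Phi$ have degree at most $n\le3d$, and let $\tilde\omega$ be any family of the Wick variables. Then
\[
\|\nabla_{\tilde\omega}\Phi\|\le\sqrt n\,\|\Phi\|,\qquad
\|\ip\Phi{\tilde\omega}\|\le\sqrt{n+1}\,\|\Phi\|,\qquad
\|\zeta_t\Phi\|\le Cd^{3/2}\|\Phi\| .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:fock}, the gradient multiplies the squared norm of the part of degree $l$ in $\tilde\omega$ by $l$. Contraction with $\tilde\omega$ is the adjoint of the gradient, which gives the second bound. Gaussian integration by parts in $G_t$ gives
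\[
[\zeta_t\Phi]=\frac{Z_t}\varrho[\Phi]-\frac1\varrho[\partial_{\zeta_t}\Phi]+\tau[\omega_t^\circ\Phi].
\]
Since $\partial_{\zeta_t}\Phi=\tau^{-1}\partial_{\omega^\circ_t}\Phi$ and $|Z_t|\le d$, the third bound follows from the first two.
\end{proof}

The induction runs over a class larger than the polynomials in $X$. A \emph{test polynomial} $F(u,v,r)$ has deterministic real coefficients and degree at most $d$ in finitely many of the variables $u_{tj}$ ($t\ge1$, $j\le N$), $v_j$ ($j\le N$) and $r_t$ ($t\le T$). We write $u_t$ for row $t$ of $u$. Let $\bar F$ be the value of $F$ at
\[
\bar u=\omega M+\zeta p^\top,\qquad \bar v=p+\sigma\omega',\qquad \bar r=\zeta/\sqrt N+\sigma\omega'',
\]
and set $\|F\|=\|\bar F\|$.

The first $T$ rows of $\bar u$ represent $X$. The vectors $\bar v$ and $\bar r$ are noisy copies of $p$ and $\zeta/\sqrt N$; they keep the class closed under contraction with these vectors. The rows $t>T$ are \emph{spare rows}. If the spare row $u_k$ does not occur in the array $A=(A_j)_{j\le N}$, then \eqref{eq:fock} gives
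\begin{equation}\label{eq:spare}
\|\ip A{u_k}\|=\|M\bar A\| .
\end{equation}
Differentiating $\bar F$ in $\omega,\omega',\omega''$ and using Lemma~\ref{lem:basic} gives
\begin{equation}\label{eq:grad}
\|M\overline{\nabla_uF}\|\le\sqrt d\,\|F\|,\qquad \|\nabla_uF\|\le d^{3/2}\|F\|,\qquad \|\nabla_vF\|,\ \|\nabla_rF\|\le d^{13/2}\|F\| .
\end{equation}

For an array $\Delta$ of expressions of degree at most two, let $|\Delta|_*$ be the least $c$ such that $\|\ip\Phi\Delta\|\le c\|\Phi\|$ for all $\Phi$ of degree at most $2d$.

\begin{lemma}\label{lem:pert}
Let $\epsilon=d^{3/2}|\Delta_u|_*+d^{13/2}(|\Delta_v|_*+|\Delta_r|_*)$. Every test polynomial satisfies
\[
\|F(\bar u+\Delta_u,\bar v+\Delta_v,\bar r+\Delta_r)-\bar F\|\le(e^\epsilon-1)\|F\|.
\]
\end{lemma}

\begin{proof}
Expand by Taylor's formula. The term of order $(k,l,m)$ is $1/(k!\,l!\,m!)$ times the contraction of $\overline{\nabla_u^k\nabla_v^l\nabla_r^mF}$ with $\Delta_u^{\otimes k}\otimes\Delta_v^{\otimes l}\otimes\Delta_r^{\otimes m}$. All intermediate expressions have degree at most $2d$. Bound the contractions one at a time by $|\cdot|_*$, and bound the derivatives one at a time by \eqref{eq:grad}. Summing over $(k,l,m)\ne0$ gives the claim.
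\end{proof}

\begin{lemma}\label{lem:orth}
Consider independent groups of random variables, called sites. Let each $\Phi_i$ be a sum of square-integrable terms that each depend on at most $k$ sites, and possibly on further independent variables. Assign a site to each index $i$, with at most $L$ indices per site, and let $\E_i$ average over that site. Then
\[
\Big\|\sum_i(\Phi_i-\E_i\Phi_i)\Big\|^2\le kL\sum_i\|\Phi_i\|^2 .
\]
\end{lemma}

\begin{proof}
Write the orthogonal Hoeffding decomposition $\Phi_i=\sum_{|A|\le k}\Phi_{i,A}$ over sets $A$ of sites. The $A$-component of the sum on the left is the sum of $\Phi_{i,A}$ over the at most $kL$ indices whose site lies in $A$. Apply the Cauchy--Schwarz inequality and sum over $A$.
\end{proof}

The functions $q$ and $J$ enter only through the next lemma, which is proved in the appendix.

\begin{lemma}\label{lem:site}
Let $\phi$ be a polynomial with coefficients in a real Hilbert space, in $|B|$ variables for (a) and in one variable for (b). Then
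\begin{enumerate}[(a)]
\item $\displaystyle\big|\E\,\psi(\beta_j)\phi(\beta_B)\big|^2\le q_j^\psi\;\E\sum_{l\ge0}\frac{|\nabla^l\phi(\beta_B)|^2}{s^l\,l!}$ \ for $j\in B$;
\item $\displaystyle\big|\E\,\eta_t\phi(\eta_t)\big|^2\le\gamma_t^2\;\E\sum_{l\ge0}\frac{|\E_{G_t}\phi^{(l)}(\eta_t)|^2}{\lambda^l\,l!}$.
\end{enumerate}
\end{lemma}

We will prove two statements by induction on $n\le d$.
\begin{itemize}
\item[$(\mathrm C_n)$] $\|\ip{\bar A}p\|^2\le x\|A\|^2$ for all arrays $A=(A_j)_{j\le N}$ of test polynomials of degree at most $n$.
\item[$(\mathrm R_n)$] $\|\ip{\bar H}\zeta\|^2\le sN\|H\|^2$ for all arrays $H=(H_t)_{t\le T}$ of test polynomials of degree at most $n$.
\end{itemize}
Both are trivial for $n=-1$, where the only polynomial is zero.

\subsection{Removing a Block of Columns}

Let $\E_B$ average over $\beta_B$ and over the real parts of $\omega_{tj}$ for $t\ge1$, $j\in B$.

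\begin{lemma}\label{lem:col}
Assume $(\mathrm R_{n-1})$. If $F$ has degree at most $n$ and $j\in B$, then
\[
\big\|\E_B\big(\psi(\beta_j)[\bar F]\big)\big\|\le\Big((q_j^\psi)^{1/2}+Cd^{-2}\|\psi(\beta_j)\|\Big)\|F\| .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: separating the block.}
Regard $\beta_B$ as a vector in $\R^N$ that vanishes off $B$. Put $p^B=p-\beta_B/\sqrt N$ and $M^B=I-(1-\tau)p^B(p^B)^\top/\varrho$. For any test polynomial $P$, let $P^B$ be its value at
\[
u=\omega M^B+\zeta(p^B)^\top+\bar r\beta_B^\top,\qquad v=p^B+\sigma\omega',\qquad r=\bar r,
\]
where $\bar r_t=0$ in the spare rows. At this point $u_{ti}=\omega_{ti}+\bar r_t\beta_i$ for $i\in B$. No other argument involves the variables averaged by $\E_B$.

The displacements from $(\bar u,\bar v,\bar r)$ are
\[
\Delta_u=\omega(M^B-M)+\sigma\omega''\beta_B^\top,\qquad \Delta_v=-\beta_B/\sqrt N,\qquad\Delta_r=0,
\]
where the term with $\omega''$ occurs only in rows $t\le T$. We have $|\beta_B|\le Cd$, and $M^B-M$ has operator norm at most $Cd/\sqrt N\le Cd^{-9}$. Lemma~\ref{lem:basic} gives $|\Delta_u|_*\le Cd^{-9/2}$ and $|\Delta_v|_*\le Cd^{-9}$. By Lemma~\ref{lem:pert},
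\begin{equation}\label{eq:colpert}
\|P^B-\bar P\|\le Cd^{-2}\|P\|\qquad\text{for every test polynomial }P.
\end{equation}

\emph{Step 2: expanding in the block.}
For a fixed $c\in\R^B$, define the array $H_{l,c}$ as follows. Take all $l$-th derivatives of $F$ in the variables $u_{ti}$ with $t\le T$ and $i\in B$. Then, for $i\in B$, substitute $u_{ti}=r_tc_i$ if $t\le T$ and $u_{ti}=0$ if $t>T$. The result has degree at most $n-l$ and does not involve the columns of $u$ in $B$.

Put $\phi(c)=[H_{0,c}^B]$. This is a polynomial in $c$, and its coefficients are random variables independent of those averaged by $\E_B$. By \eqref{eq:fock} and the chain rule,
\begin{gather}
\E_B\big(\psi(\beta_j)[F^B]\big)=\E_{\beta_B}\big(\psi(\beta_j)\phi(\beta_B)\big),\qquad \nabla^l\phi(c)=\big[\ip{H_{l,c}}{r^{\otimes l}}^B\big],\label{eq:col1}\\
\|F^B\|^2\ge\E_{c\sim\beta_B}\sum_l\frac{\|H^B_{l,c}\|^2}{l!}.\label{eq:col2}
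\end{gather}
In \eqref{eq:col1} the $l$ row indices are contracted and the $l$ column indices remain.

\emph{Step 3: using the hypothesis.}
By $(\mathrm R_{n-1})$ and Lemma~\ref{lem:basic}, every array $H$ of degree at most $n-1$ satisfies
\[
\|\ip Hr\|\le(\sqrt s+\sigma\sqrt d)\|H\|.
\]
Contract the $l$ row indices of $H_{l,c}$ one at a time. Before each contraction the degree is at most $n-1$. Since $l\sigma\sqrt d\le d^{-2}$, this bound and \eqref{eq:colpert} give
\[
\|\nabla^l\phi(c)\|\le(1+Cd^{-2})\,s^{l/2}\,\|H^B_{l,c}\| .
\]
Now apply Lemma~\ref{lem:site}(a) in the Hilbert space $L^2$, and use \eqref{eq:col1} and \eqref{eq:col2}:
\[
\big\|\E_B\big(\psi(\beta_j)[F^B]\big)\big\|\le(1+Cd^{-2})(q_j^\psi)^{1/2}\|F^B\| .
\]
Finally, replace $F^B$ by $\bar F$. By \eqref{eq:colpert} and the conditional Cauchy--Schwarz inequality, the left side changes by at most $Cd^{-2}\|\psi(\beta_j)\|\,\|F\|$. Since $q_j^\psi\le\|\psi(\beta_j)\|^2$, the lemma follows.
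\end{proof}

\subsection{Removing a Row}

We first record a consequence of $(\mathrm C_{n-1})$. Every vector $a$ satisfies $|a|^2\le|Ma|^2+\ip ap^2/\varrho$. Substituting this into $(\mathrm C_{n-1})$ and rearranging shows that arrays $A$ of degree at most $n-1$ satisfy
\begin{equation}\label{eq:proj}
\|\ip{\bar A}p\|^2\le\lambda\|M\bar A\|^2,\qquad\|A\|^2\le\frac\varrho{\varrho-x}\|M\bar A\|^2 .
\end{equation}
Thus the direction $p$, in which $X$ has no noise, is controlled by the other directions. If the spare row $u_k$ does not occur in $A$, then \eqref{eq:spare}, \eqref{eq:proj} and Lemma~\ref{lem:basic} give
\begin{equation}\label{eq:swap}
\|\ip Av\|\le(1+C\sigma\sqrt d)\,\sqrt\lambda\;\|\ip A{u_k}\| .
\end{equation}

For $t\le T$, let $\E_t$ average over $Z_t$ and over the real parts of $\omega^\circ_t$ and of the row $\omega_t$.

\begin{lemma}\label{lem:row}
Assume $(\mathrm C_{n-1})$. If $F$ has degree at most $n$, then
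\[
\big\|\E_t[\zeta_t\bar F]\big\|\le\big((1+Cd^{-2})\gamma_t+Cd^{-1/2}\big)\|F\| .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: separating the row.}
For a test polynomial $P$, let $P^t$ be its value at $(\bar u,\bar v,\bar r)$ after two changes:
\[
u_t=\omega_tM+\zeta_t\bar v,\qquad r_t=\sigma\omega''_t .
\]
At this point $u_t$ is the only argument that involves $\zeta_t$ or $\omega_t$. The displacements are $\sigma\zeta_t\omega'$ in $u_t$ and $-\zeta_t/\sqrt N$ in $r_t$. Lemma~\ref{lem:basic} gives $|\Delta_u|_*\le Cd^{-4}$ and $|\Delta_r|_*\le Cd^{-17/2}$. By Lemma~\ref{lem:pert},
\begin{equation}\label{eq:rowpert}
\|P^t-\bar P\|\le Cd^{-2}\|P\|\qquad\text{for every test polynomial }P.
\end{equation}

\emph{Step 2: expanding in the row.}
For a fixed real $z$, put $\eta=(z+\ii\sqrt\varrho\,G)/\varrho$ and
\[
A_{l,z}=\E_G\big(\nabla^l_{u_t}F\big)\big|_{u_t=\eta v}.
\]
This is an array of real test polynomials of degree at most $n-l$, with $l$ indices in $\{1,\dots,N\}$. It does not involve $u_t$.

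Put $\phi(c)=[(F|_{u_t=cv})^t]$. This is a polynomial in the scalar $c$, and its coefficients are independent of the variables averaged by $\E_t$. By \eqref{eq:fock} and the chain rule,
\begin{gather}
\E_t[\zeta_tF^t]=\E_{Z_t,G_t}\big(\eta_t\phi(\eta_t)\big),\qquad \E_G\,\phi^{(l)}(\eta)=\big[\ip{A_{l,z}}{v^{\otimes l}}^t\big],\label{eq:row1}\\
\|F^t\|^2\ge\E_{z\sim Z_t}\sum_l\frac{\|M^{\otimes l}A^t_{l,z}\|^2}{l!}.\label{eq:row2}
\end{gather}
For \eqref{eq:row2}, we first set $\omega_t^\circ=0$ and then expand in $\omega_t$.

\emph{Step 3: using the hypothesis.}
Choose distinct spare rows $u_{k_1},\dots,u_{k_l}$ that do not occur in $F$. In $\ip{A_{l,z}}{v^{\otimes l}}$, replace the $l$ factors $v$ by these rows, one at a time. At each replacement, the array obtained by contracting the other $l-1$ indices has degree at most $n-1$. It does not involve the new row, so \eqref{eq:swap} applies. Together with \eqref{eq:rowpert}, this gives
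\[
\big\|\ip{A_{l,z}}{v^{\otimes l}}^t\big\|\le(1+Cd^{-2})\lambda^{l/2}\big\|\ip{A_{l,z}}{u_{k_1}\otimes\dots\otimes u_{k_l}}^t\big\|
=(1+Cd^{-2})\lambda^{l/2}\|M^{\otimes l}A_{l,z}^t\| .
\]
The equality is \eqref{eq:fock} applied to the spare rows. Lemma~\ref{lem:site}(b), with \eqref{eq:row1} and \eqref{eq:row2}, now gives
\[
\|\E_t[\zeta_tF^t]\|\le(1+Cd^{-2})\gamma_t\|F^t\|.
\]
Finally, $\|\zeta_t(F^t-\bar F)\|\le Cd^{3/2}d^{-2}\|F\|$ by Lemma~\ref{lem:basic} and \eqref{eq:rowpert}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

\emph{The induction.}
Let $0\le n\le d$, and assume $(\mathrm C_{n-1})$ and $(\mathrm R_{n-1})$.

Let $A$ have degree at most $n$. Take as sites the groups of variables averaged by the $\E_B$. Each $[\bar A_j]$ has degree at most $3d$ in $\beta$ and the real parts of $\omega$. So $\psi(\beta_j)[\bar A_j]$ is a sum of terms that depend on at most $3d+1$ sites. Its norm is at most $Cd\|A_j\|$. Lemmas~\ref{lem:orth} and~\ref{lem:col} give
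\begin{align}
\Big\|\sum_j\psi(\beta_j)[\bar A_j]\Big\|
&\le\sum_B\sum_{j\in B}\big\|\E_B\big(\psi(\beta_j)[\bar A_j]\big)\big\|+Cd^{3/2}\|A\|\notag\\
&\le\Big(\big(\textstyle\sum_jq_j^\psi\big)^{1/2}+Cd^{-2}\sqrt N\Big)\|A\| .\label{eq:psi}
\end{align}
The last step uses the Cauchy--Schwarz inequality and $\sum_j\|\psi(\beta_j)\|^2\le CN$. When $\psi$ is the identity, \eqref{eq:slack} turns \eqref{eq:psi} into $(\mathrm C_n)$ for large $N$.

Next let $H$ have degree at most $n$, and take as sites the groups averaged by the $\E_t$. Each $[\zeta_t\bar H_t]$ is a sum of terms that depend on at most $d+1$ sites. Its norm is at most $Cd^{3/2}\|H_t\|$. Lemmas~\ref{lem:orth} and~\ref{lem:row} give
\[
\|\ip{\bar H}\zeta\|\le\Big((1+Cd^{-2})\big(\textstyle\sum_t\gamma_t^2\big)^{1/2}+Cd^{-1/2}\sqrt T+Cd^2\Big)\|H\| .
\]
By \eqref{eq:slack}, this gives $(\mathrm R_n)$ for large $N$.

The constants do not depend on $n$, so one lower bound on $N$ serves for all steps. Thus $(\mathrm C_d)$ holds, and \eqref{eq:psi} holds at degree $d$.

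\emph{Returning to $f$.}
Define $F(u)=\E_Gf(u+G)$, a polynomial in the first $T$ rows of $u$ with the same degree as $f$. Inverting the Gaussian smoothing gives $f(X)=\E_GF(X+\ii G)$. Given $\beta$, the arrays $G\Pi$ and $Gp$ are independent, and $Gp$ has IID $\mathcal N(0,\varrho)$ entries. Therefore
\[
f(X)=\big[F(\omega\Pi+\eta p^\top)\big].
\]
On the other hand,
\[
\bar u_t=\omega_t\Pi+\Big(\eta_t+\tau\omega_t^\circ+\frac\tau{\sqrt\varrho}\,\hat\omega_t\Big)p^\top,\qquad \hat\omega_t=\frac{\ip{\omega_t}p}{\sqrt\varrho}.
\]
Given $\beta$, the $\hat\omega_t$ are Wick variables independent of $\omega\Pi$. By \eqref{eq:fock}, $f(X)$ is the average of $[\bar F]$ over the real parts of $\omega^\circ$ and $\hat\omega$. The same formula bounds the variance lost in this average by the squared norm of the gradient in these variables. Using \eqref{eq:proj} and \eqref{eq:grad},
\[
\|F\|^2-\E|f|^2\le\tau^2\Big(1+\frac1\varrho\Big)\sum_t\big\|\ip{\overline{\nabla_{u_t}F}}p\big\|^2\le C\tau^2\lambda\,d\,\|F\|^2\le\frac Cd\|F\|^2 .
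\]
Hence $\|F\|^2\le(1+o(1))\E|f|^2$. Since $\E\ip f{\psi(\beta)}=\E\ip{[\bar F]}{\psi(\beta)}$, the first claim follows from \eqref{eq:psi}. Jensen's inequality gives $\E\ip fp^2\le\|\ip{\bar F}p\|^2$, so the second claim follows from $(\mathrm C_d)$. \hfill\qed

\section{Sufficient Conditions for Recovery}\label{sec:suf}

The matching upper bound is known. Define the state evolution by
\[
x_0=(\E\beta_1)^2,\qquad s_n=\alpha J(x_n),\qquad x_{n+1}=q(s_n).
\]
For each fixed $n$, Bayes generalized AMP computes a vector $R$ with $O(n+1)$ matrix--vector products. The empirical distribution of the pairs $(\beta_j,R_j)$ converges to the law of $(\beta_1,\sqrt{s_n}\beta_1+\xi)$. This is proved in \cite{BM,JM} when the update functions are Lipschitz; see also \cite{Rangan,BKMMZ}. The limiting error of AMP is therefore $\lim_n\mmse_\psi(s_n)$.

\begin{corollary}\label{cor:amp}
Suppose that $\beta_1$ is not constant and $J(x_0)>0$. For all $\alpha$ outside a countable set, every sequence of estimators of degree at most $N^{1/20}$ satisfies
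\[
\liminf_{N\to\infty}\frac1N\E|f-\psi(\beta)|^2\ge\lim_{n\to\infty}\mmse_\psi(s_n).
\]
\end{corollary}

\begin{proof}
Put $\Psi_\alpha(x)=q(\alpha J(x))$. This map is continuous and nondecreasing, with values in $[x_0,\rho)$. So $x_n$ increases to a limit $x_\infty(\alpha)$, which is the least fixed point in $[x_0,\rho)$, or $\rho$ if there is none. This limit is nondecreasing in $\alpha$.

Let $x_+(\alpha)$ be the infimum of the points satisfying \eqref{eq:barrier}, or $\rho$ if there are none. Monotonicity gives $x_\infty\le x_+$. The function $q$ is strictly increasing \cite{GWSV}, and $J\ge J(x_0)>0$ on $[x_0,\rho)$. For $\alpha'>\alpha$ we thus have $\Psi_{\alpha'}(x)>\Psi_\alpha(x)\ge x$ on $[x_0,x_+(\alpha))$. Hence
\[
x_\infty(\alpha)\le x_+(\alpha)\le x_\infty(\alpha').
\]
So $x_\infty=x_+$ wherever $x_\infty$ is continuous in $\alpha$, which excludes only countably many values.

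If $x_+<\rho$, apply Theorem~\ref{thm:main} along points that satisfy \eqref{eq:barrier} and decrease to $x_+$. If $x_\infty=\rho$, then $s_n\to\infty$ and the claimed bound is zero.
\end{proof}

\subsection{Discussion}

\noindent\textbf{Uninformative starting points.}
If $J(x_0)=0$, state evolution never leaves its starting point, while a spectral method may. Theorem~\ref{thm:main} still applies. It asks for a point at which the map lies strictly below the diagonal, so an unstable fixed point does not count as a barrier.

\noindent\textbf{Supports of fixed size.}
The proof also applies when $S$ is a uniform set of size $K=(\kappa+o(1))N$ and the nonzero coefficients are IID, as in \cite{AAS}. Exchangeability gives the same conditional model. Any two blocks are asymptotically independent, so the block averages have the same limits.

\noindent\textbf{Scope.}
The converse is unconditional within its class of estimators. It is not a lower bound for all polynomial-time algorithms. For example, lattice reduction solves some noiseless problems with discrete coefficients from very few samples \cite{GZ}. The upper bound quoted above concerns AMP itself; we do not prove here that polynomials approximate AMP in mean square. We have not optimized the exponent $1/20$.

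\section{Applications with Linear Observations}\label{sec:lin}

Let $Y=Z+\sigma_w\xi$ with $\sigma_w\ge0$. Gaussian conditioning gives $J(x)=1/(\rho-x+\sigma_w^2)$. With $\Delta=\rho-x$, Theorem~\ref{thm:main} takes the following form.

\begin{theorem}\label{thm:lin}
Let $\Delta>0$ and $s=\alpha/(\Delta+\sigma_w^2)$, and suppose that $\mmse(s)>\Delta$. Then estimators of degree at most $N^{1/20}$ have mean-square error at least $\mmse_\psi(s)-o(1)$ per coordinate.
\end{theorem}

For noiseless observations, define
\[
\alpha_*=\sup_{s>0}\,s\,\mmse(s).
\]
If $\alpha<\alpha_*$, choose $s$ with $s\,\mmse(s)>\alpha$ and put $\Delta=\alpha/s$. The error for $\beta$ is then bounded away from zero. If $0<\Pr[\beta_1\ne0]<1$, so is the error for the support indicator. If $\alpha>\alpha_*$, the errors $\Delta_n=\rho-x_n$ of state evolution satisfy
\[
\Delta_{n+1}=\mmse(\alpha/\Delta_n)\le(\alpha_*/\alpha)\Delta_n,
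\]
so they tend to zero.

\begin{corollary}
Let $\beta_1$ be standard Gaussian with probability $\kappa\in(0,1)$ and zero otherwise, and let $Y=Z$. Then $\alpha_*>\kappa$. For $\kappa<\alpha<\alpha_*$, exhaustive search recovers $\beta$ exactly with probability tending to one. In the same range, estimators of degree at most $N^{1/20}$ have error per coordinate bounded away from zero, both for $\beta$ and for $S$.
\end{corollary}

\begin{proof}
Let $\pi=\Pr[\beta_1\ne0\mid R]$, where $R=\sqrt s\,\beta_1+\xi$. Then
\[
s\,\mmse(s)=\frac{\kappa s}{1+s}+\frac{s^2}{(1+s)^2}\,\E\big[R^2\pi(1-\pi)\big].
\]
For large $s$, the event $1\le|R|\le2$ has probability bounded below, and $\pi$ is of order $s^{-1/2}$ on it. Thus $s\,\mmse(s)\ge\kappa-1/s+cs^{-1/2}>\kappa$ for some $c>0$ and all large $s$.

If $\alpha>\kappa$, then $T>K$ with probability tending to one. In that case $Y$ almost surely lies in the span of no set of at most $K$ columns other than $S$. So the sparsest solution is $\beta$. The last claim follows from Theorem~\ref{thm:lin}.
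\end{proof}

\section{Applications with Nonlinear Observations}\label{sec:non}

\subsection{Binary Regression}

Let $Y=\mathrm{sign}(Z+\sigma_w\xi)$ with $\sigma_w\ge0$. Write $\varphi$ for the standard normal density and $\mathcal Q$ for its upper tail. Then
\[
J(x)=\frac1V\,\E\,\frac{\varphi(U)^2}{\mathcal Q(U)\mathcal Q(-U)},\qquad V=\rho-x+\sigma_w^2,\quad U=\xi\sqrt{x/V}.
\]
Since $J(x_0)>0$, Corollary~\ref{cor:amp} applies to every nonconstant coefficient distribution satisfying (A2).

For uniform $\pm1$ coefficients without noise, this model is the binary perceptron. The numerical evaluation in \cite{BKMMZ} places the last barrier of state evolution at $\alpha\approx1.493$. The information threshold is $\alpha\approx1.249$. Theorem~\ref{thm:main} shows that low-degree estimators fail between these two thresholds.

\subsection{Phase Retrieval}

Let $Y=|Z|$, $\E\beta_1=0$ and $\rho=1$. Then $\E[Z\mid\Omega,Y]=Y\tanh(Y\Omega/(1-x))$. By dominated convergence, as $x\downarrow0$,
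\[
J(x)=x\,\E(\xi^2-1)^2+o(x)=2x+o(x).
\]
Also $q(s)=s+o(s)$ as $s\downarrow0$ \cite{GWSV}. For $\alpha<1/2$, condition \eqref{eq:barrier} therefore holds for all small $x$. By \eqref{eq:overlap}, low-degree estimators then have vanishing normalized overlap with $\beta$. By \eqref{eq:mse}, they estimate the support no better than its prior mean does.

The value $1/2$ is the spectral threshold of Mondelli and Montanari \cite{MM}. Our bound holds for every centered coefficient distribution satisfying (A2), including sparse ones. For larger $\alpha$, \eqref{eq:overlap} keeps the overlap below its maximum as long as \eqref{eq:barrier} has a solution.

\section{Conclusions}

We have given a single condition that limits low-degree recovery for every observation channel, when the variables are Gaussian and the sparsity is linear. It uses the derivative of the mutual information that governs unrestricted decoding, and it generically coincides with the point where Bayes AMP stops. It remains open to treat non-Gaussian variables and to raise the degree from $N^{1/20}$ to the order of $N$.

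\appendix

\subsection{Proof of Lemma \ref{lem:scalar}}

(a) Conditional expectation is a contraction in $L^2$. By uniform integrability we may therefore truncate and assume $|V_n|,|V|\le c$. Then
\[
\E[\E[V|O]^2]=\sup_{|g|\le c}\E[2Vg(O)-g(O)^2],
\]
and the right side is Lipschitz in total variation.

(b) The laws of $(\beta_1,\sqrt s\beta_1+\xi)$ and of $(\xi_1,Z-\Omega,Y)$ are continuous in total variation in $s$ and $x$, respectively. So continuity follows from (a). Adding noise to the observation shows that $q_\psi$ is nondecreasing.

For $x<x'$, couple the two models so that $\Omega$, $\Omega'-\Omega$ and $Z-\Omega'$ are independent. Then
\[
\E\Big[\frac{Z-\Omega'}{\rho-x'}\,\Big|\,\Omega,Z\Big]=\frac{Z-\Omega}{\rho-x}.
\]
Condition both sides on $(\Omega,Y)$. Jensen's inequality gives $J(x)\le J(x')$.

(c) By truncation and scaling, assume $|\psi|\le1$. Given $\beta$ and $R$, draw independent signs $V_i$ with mean $\psi(\beta_i)$, and put $O_i=(R_i,V_i)$. Since $I(\beta_1;O_1)<\infty$, for each $\epsilon>0$ there is a finite quantization $\tilde\beta_1$ of $\beta_1$ with $I(\beta_1;O_1\mid\tilde\beta_1)\le\epsilon$.

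Given its own multiset, the vector $\tilde\beta$ is a uniform arrangement and is independent of $\mathcal M$. That multiset takes polynomially many values in $L$. Hence
\[
I(\mathcal M;O)\le I(\mathcal M;\tilde\beta)+I(\beta;O\mid\tilde\beta)\le C_\epsilon\log(L+1)+L\epsilon .
\]
So $I(\mathcal M;O)=o(L)$. The $V_i$ are independent given $R$, and therefore
\[
L\,I(V_1;\mathcal M\mid R)\le I(V;\mathcal M\mid R)\le I(\mathcal M;O).
\]
Pinsker's inequality now gives
\[
q^L_\psi(s)-q_\psi(s)=\E\big(\E[V_1\mid R,\mathcal M]-\E[V_1\mid R]\big)^2\le2I(V_1;\mathcal M\mid R)\to0 .
\]
\hfill\qed

\subsection{Proof of Lemma \ref{lem:site}}

(a) Let $R=\sqrt s\,\beta_B+\xi$, and put
\[
h(R)=\E_G\,\phi\big((R+\ii G)/\sqrt s\big)=\E_G\,\phi\big(\beta_B+(\xi+\ii G)/\sqrt s\big).
\]
By \eqref{eq:fock}, $\E[h\mid\beta_B]=\phi(\beta_B)$ and $\E|h|^2=\E\sum_l|\nabla^l\phi(\beta_B)|^2/(s^l\,l!)$. Hence
\[
\E\,\psi(\beta_j)\phi(\beta_B)=\E\big[\E[\psi(\beta_j)\mid R]\,h(R)\big].
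\]
The Cauchy--Schwarz inequality gives the claim.

(b) Drop the index $t$. Put $c=(\Omega+\ii\sqrt x\,G')/x$, where $G'$ is a further standard Gaussian, and let $h(\Omega)=\E_{G'}\phi(c)$. Since $1/x=1/\varrho+1/\lambda$, we may write $G'/\sqrt x=G/\sqrt\varrho+G''/\sqrt\lambda$ with independent standard Gaussians $G$ and $G''$. Then
\[
c=\eta+(\xi+\ii G'')/\sqrt\lambda .
\]
By \eqref{eq:fock},
\[
\E|h(\Omega)|^2=\E\sum_l\frac{|\E_G\phi^{(l)}(\eta)|^2}{\lambda^l\,l!},\qquad \E\,\eta\phi(\eta)=\E\,c\,\phi(c).
\]
Integration by parts in $G'$ gives $\E_{G'}\,c\,\phi(c)=\Omega h(\Omega)/x-h'(\Omega)$. Given $Z$, the variable $\Omega$ is Gaussian with mean $xZ/\varrho$ and variance $x(\varrho-x)/\varrho$. A second integration by parts therefore gives
\[
\E\,\eta\phi(\eta)=\E\Big[h(\Omega)\Big(\frac\Omega x-\frac{\varrho\,\Omega-xZ}{x(\varrho-x)}\Big)\Big]=\E\Big[h(\Omega)\,\frac{\E[Z-\Omega\mid\Omega]}{\varrho-x}\Big].
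\]
The Cauchy--Schwarz inequality completes the proof. \hfill\qed

\end{document}
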